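# Optimally Increasing Vertex Connectivity by One in $\tilde O(m+k^3n)$ Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Given an undirected graph with $n$ vertices, $m$ edges and vertex connectivity $k$, we find a *minimum* set of new edges that raises the connectivity to $k+1$. The algorithm is randomized and runs in $O(m)+\min\{\tilde O(k^3n),\,k^2n^{1+o(1)}\}$ time. This is near-linear for polylogarithmic $k$. For every $k$, it improves Végh's $O(kn^7)$ exact algorithm (STOC'10) by a factor of at least $n^{5-o(1)}$. It is also faster than the quadratic-time approximation algorithm of Cheriyan and Thurimella (STOC'96), which answers a question of Hua, Li, Park and Saranurak (2024).

The main tool is a structural theorem. Suppose that a set of new edges destroys every cut in a maximal non-crossing family of minimum vertex cuts. Then its endpoints can be paired up again, in one top-down pass, so that it destroys *all* minimum vertex cuts.

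## 1 Introduction

Let $G=(V,E)$ be an undirected graph with vertex connectivity $k$, where $1\le k\le n-2$. An *augmenting set* is a set $F$ of new edges such that $G+F$ is $(k+1)$-connected. Any pair of vertices may be added. We study the problem of finding an augmenting set of the minimum size, denoted $\mathrm{opt}(G)$.

There are two simple lower bounds. Let $b(G)$ be the largest number of components left by a minimum vertex cut. Let $t(G)$ be the largest number of disjoint vertex sets that are each cut off by $k$ vertices. Then
$$\mathrm{opt}(G)\ \ge\ \beta(G):=\max\{\lceil t(G)/2\rceil,\ b(G)-1\}.$$
The inequality can be strict. For example, $K_{3,3}$ has $\beta=3$ and $\mathrm{opt}=4$.

**History.** Linear or almost-linear exact algorithms are known for $k\le3$ [ET76, HR91, Hsu00]. For general $k$, Jordán [Jor95, Jor97] gave a polynomial algorithm with additive error $O(k)$. Cheriyan and Thurimella [CT99] implemented the algorithm of [Jor95] in $\tilde O(\min(k,\sqrt n)\,k^2n^2)$ time. Jackson and Jordán [JJ05] solved the problem in polynomial time for each fixed $k$, even when the connectivity must rise by more than one. Liberman and Nutov [LN07] solved the case $b(G)>k$. Finally, Végh [Veg11] gave an exact algorithm for all $k$. To our knowledge, its $O(kn^7)$ running time has not been improved.

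By contrast, edge connectivity can be augmented optimally in near-linear time [CLP22]. Hua, Li, Park and Saranurak [HLPS24] took a first step toward a vertex analogue by computing $b(G)$ in $\tilde O(m+k^5n)$ time. They asked whether the augmentation algorithm of [Jor95, CT99] could be accelerated as well. (The variant in which the new edges must come from a given list is NP-hard; see [KT26] for recent work on it.)

**Our Contribution.** We answer this question with an algorithm that is both fast and exact.

**Theorem 1.1.** *There is a randomized algorithm that, with high probability, finds a minimum augmenting set of $G$ in $O(m)+\min\{\tilde O(k^3n),\,k^2n^{1+o(1)}\}$ time.*

The first bound equals the time that the local flow algorithm of [FNSYY20] needs just to compute $k$. The second uses almost-linear maximum flow [CKLPGS22].

The algorithm rests on the following theorem. A *skeleton* is a maximal family of pairwise non-crossing minimum vertex cuts; crossing is defined in Section 3.

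**Theorem 1.2.** *Let $\mathcal K$ be a skeleton, and let $F$ be a multiset of new edges such that $(G+F)\setminus S$ is connected for every $S\in\mathcal K$. Then some multiset $F'$ with the same degrees as $F$ makes $G+F'$ $(k+1)$-connected.*

**Technical Highlights.** Skeletons are due to Frank and Végh [FV08]. Végh [Veg11] proved that a skeleton determines the *value* $\mathrm{opt}(G)$, and computed that value using Fleiner's reduction to matching [Fle97]. Theorem 1.2 turns this single matching into the *edges* of an optimal solution, and its proof does not use Végh's min-max formula. Repairing a cover of a cross-free family by exchanging endpoints is an idea that Frank [Fra99] used for path systems.

We add two algorithmic ingredients. The first is a way to search among the cuts that do not cross a given family, using one flow. The second is a randomized step that finds a constant fraction of an optimal solution at once, whenever that solution is large.

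**Organization.** Section 2 gives an overview and Section 3 the preliminaries. Section 4 reviews the reduction to matching. Section 5 proves Theorem 1.2, and Section 6 turns it into an algorithm. Sections 7 and 8 reduce every instance to one on which that algorithm is fast. Section 9 proves Theorem 1.1, and Section 10 lists open problems.

## 2 Technical Overview

### 2.1 The Bottleneck

Végh's algorithm tests each candidate edge by adding it and recomputing the optimum value. It therefore builds up to $\Theta(n^2)$ skeletons. The approximation algorithms of [Jor95, CT99] add up to $\Theta(n)$ edges one at a time, and run global flows for each. To get below quadratic time, we must avoid both kinds of repetition.

The relevant parameter is the number of *cores*, that is, inclusion-minimal vertex sets cut off by $k$ vertices.

### 2.2 Few Cores

The small sides of the cuts in a skeleton form a laminar forest. If this forest has $s$ leaves, we build it with $\tilde O(s)$ flows and solve a matching problem on $O(s)$ vertices.

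We then visit the sets $A$ of the forest from largest to smallest, and repair the cuts that cross the cut of $A$. This order ensures that each offending set meets $A$ in exactly one *child* of $A$. It is therefore enough to give each child one suitable edge, which Hall's theorem allows. Only the branching points of the forest need any work, so the repair takes $O(s)$ flows.

### 2.3 Many Cores

With $\Omega(k\log n)$ cores, the lower bound $\beta$ is exact. This tells us which edges are safe to add. If some cut leaves very many components, we join cores across that cut. Otherwise we pair cores at random, find the obstructions that result, and withdraw one edge for each. A constant fraction of the pairs survives. After $O(\log n)$ rounds, only $\tilde O(k)$ cores remain.

## 3 Preliminaries

For $X\subseteq V$, let $N(X)$ be the set of neighbors of $X$ outside $X$. Put $N[X]=X\cup N(X)$ and $X^*=V\setminus N[X]$.

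A *cut* is a set $S$ of $k$ vertices such that $G\setminus S$ is disconnected. We call the components of $G\setminus S$ the *components of $S$*. The cut is *plain* if it has two components and a *shredder* otherwise. Every vertex of $S$ has a neighbor in every component.

A *fragment* is a set $X$ with $X,X^*\ne\emptyset$ and $|N(X)|=k$. Equivalently, it is a union of some, but not all, components of a cut. It is *plain* if its cut $N(X)$ is plain. For fragments $X$ and $Y$ we have $X^{**}=X$, and $X\subseteq Y$ if and only if $Y^*\subseteq X^*$. Also $|X|+|X^*|=2h$, where $h=(n-k)/2$.

We compare disjoint sets by size, breaking ties by their first vertex in a fixed order. A fragment $X$ is *small* if it is smaller than $X^*$, and *large* otherwise.

An edge *covers* $X$ if it joins $X$ to $X^*$. Thus $F$ is augmenting exactly when it covers every fragment. Cuts and fragments of $G+F$ always refer to the original $k$. So the fragments of $G+F$ are the fragments of $G$ that $F$ does not cover.

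The lemmas in this section are standard or close to statements in [Jor95, FV08, Veg11]. We prove them in Appendix A.

Fragments $X$ and $Y$ are *dependent* if $X\cap Y\neq\emptyset$ and $X^*\cap Y^*\ne\emptyset$.

**Lemma 3.1.** *Let $X$ and $Y$ be intersecting fragments.*

1. *If $X\cup Y$ omits at least $k$ vertices, then $X\cap Y$ is a fragment. If it omits more than $k$, as it does when both are small, then $X$ and $Y$ are dependent.*
2. *If $X$ and $Y$ are dependent, then $X\cap Y$ and $X\cup Y$ are fragments, with $(X\cap Y)^*=X^*\cup Y^*$ and $(X\cup Y)^*=X^*\cap Y^*$.*

Two fragments with different cuts *cross* if they are dependent and neither contains the other. Two cuts *cross* if some of their fragments do.

Distinct cuts $S$ and $S'$ are *nested* if there are components $D$ of $S$ and $D'$ of $S'$ with the following property: all other components of $S$ lie in $D'$, and all other components of $S'$ lie in $D$.

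**Lemma 3.2.** *Let $S\ne S'$ be cuts.*

1. *If $S'$ is disjoint from some component of $S$, then the cuts are nested.*
2. *If they have dependent fragments and do not cross, then they are nested.*
3. *If they cross, then both are plain.*

Say that $P$ *splits* $X$ if $X$ has vertices both inside and outside $P$. For a plain fragment $P$, the definition of crossing reads
$$X\text{ crosses }P\iff P\text{ splits }X\ \text{ and }\ P^*\text{ splits }X^*.\tag{1}$$
For a family $\mathcal P$ of plain cuts, a fragment is *$\mathcal P$-free* if its cut crosses no member of $\mathcal P$.

**Lemma 3.3.** *The intersection and union of two dependent $\mathcal P$-free fragments are $\mathcal P$-free.*

An *$S$-edge* joins two different components of the cut $S$. Let $F/S$ be the multigraph that the $S$-edges of $F$ form on these components. To *re-pair at $S$* is to replace some $S$-edges of $F$ by $S$-edges with the same multiset of ends.

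**Lemma 3.4.**

1. *Re-pairing at $S$ does not change $F/S'$ for any cut $S'\neq S$ that does not cross $S$.*
2. *If $F/S$ has $q$ vertices, at least $q-1$ edges and no isolated vertex, then it can be made connected by re-pairing at $S$, in linear time.*

A *core* is an inclusion-minimal fragment. By Lemma 3.1, the small cores are disjoint. We write $s$ for their number.

**Lemma 3.5.** *If $s>k$, then all cores are disjoint and at most one is large. In particular, $t(G)\in\{s,s+1\}$ is the number of cores.*

Until Section 9 we assume that $k$ is known and $m=O(kn)$. We write $\Phi=\min\{k^2n,(kn)^{1+o(1)}\}$. A flow of value at most $k+1$ can then be found in $O(\Phi)$ time, by augmenting paths or by [CKLPGS22].

## 4 Végh's Reduction to Matching

This section gives a self-contained version of the reduction in [Veg11, Fle97]. Fix a skeleton $\mathcal K$. By Lemma 3.2, it contains every shredder.

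**Definition 4.1 (Demands, nodes, groups).** For $S\in\mathcal K$, let $L_S$ be its largest component.

- The other components of $S$ are its *ordinary demands*. A shredder also has one *special demand*, namely whichever of $L_S$ and $L_S^*$ is small.
- A *node* is a demand that is maximal among the demands containing the same small cores.
- Nodes $A$ and $A'$ are *compatible* if $A\subseteq A'^*$ and they are not two ordinary demands of one cut.
- A *group* is a chain of nodes under inclusion, or the union of two chains whose tops are compatible.

All demands are small, and every small core is a demand. Intersecting demands are dependent, and their cuts do not cross. It follows that the demands form a laminar family and that there are fewer than $2s$ nodes. The *children* of a demand are the maximal demands properly inside it.

Let $\gamma$ be the least number of groups that partition the nodes. One chain per small core suffices, so $\gamma\le s$.

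**Fact 4.2.** *If demands $A$ and $A'$ satisfy $A\cap A'^*\ne\emptyset$ and $A'\cap A^*\ne\emptyset$, then $A\subseteq A'^*$.*

*Proof.* The fragments $A$ and $A'^*$ are dependent. If their cuts differ, they are comparable, and the large set $A'^*$ cannot lie in $A$. If the cuts coincide, then $A$ and $A'$ are incomparable demands, hence disjoint unions of components. ∎

**Lemma 4.3.** *We have $\gamma\le\mathrm{opt}(G)$. Moreover, a partition into $\gamma$ groups yields a multiset $F$ of $\gamma$ edges such that $F/S$ is connected for all $S\in\mathcal K$.*

*Proof.* Let $F$ be augmenting. For each $S\in\mathcal K$, root a spanning tree of $F/S$ at $L_S$. Assign each ordinary demand to the edge leading to its parent. Assign the special demand to any tree edge at $L_S$. The nodes assigned to an edge $uv$ form a chain containing $u$ and a chain containing $v$. If both chains are nonempty, their tops are compatible, by Fact 4.2 and because ordinary demands of one cut receive different edges. So $\gamma\le|F|$.

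Conversely, create one edge $uv$ for each group. Take $u$ in a small core inside the bottom node of the first chain, and take $v$ likewise in the second chain. If there is only one chain, with top $A$, take any $v\in A^*$. Assign every demand to the edge of the node that contains the same small cores. That edge covers the demand.

Suppose that two ordinary demands $P,P'$ of a cut $S$ receive the same edge. They then lie in compatible tops $A\supseteq P$ and $A'\supseteq P'$. The set $A$ avoids $S=N(P')$, while $S=N(P)\subseteq N[A]$. Hence $N(A)=S$. The only demand of $S$ that contains $P$ but not $P'$ is $P$, so $A=P$. Likewise $A'=P'$, which contradicts compatibility.

Thus every $F/S$ satisfies the hypothesis of Lemma 3.4(2). For plain cuts it is already connected. Re-pair at each shredder in turn. By Lemma 3.4(1), this disturbs no other cut. ∎

**Lemma 4.4.** *An optimal partition into groups is given by a maximum matching in a graph with $O(s)$ vertices.*

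*Proof.* Create two vertices $A^\uparrow$ and $A^\downarrow$ for each node $A$. Join $A^\uparrow$ to $W^\downarrow$ when $A\subsetneq W$, and join $A^\uparrow$ to $A'^\uparrow$ when $A$ and $A'$ are compatible. Matching edges of the first kind link the nodes into chains, and those of the second kind pair up tops. So matchings correspond to partitions into groups. The number of groups is the number of nodes minus the size of the matching. ∎

## 5 Repairing a Cover of the Skeleton

We now prove Theorem 1.2. List the small sides of the plain cuts of $\mathcal K$ as $A_1,\dots,A_r$, in order of non-increasing size. Let $\mathcal P_i=\{N(A_j):j\ge i\}$. We maintain the following invariant.

> Before step $i$, the multiset $F$ covers every $\mathcal P_i$-free fragment.

It holds for $i=1$, because a cut that crosses no plain member of $\mathcal K$ belongs to $\mathcal K$. For $i=r+1$, it says that $F$ covers every fragment. Step $i$ is a single re-pairing at $N(A_i)$.

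Fix $i$, and write $A=A_i$, $B=A^*$ and $S=N(A)$. Let $F_A$ consist of the edges of $F$ between $A$ and $B$.

### 5.1 Structure of Open Fragments

Call a fragment *open* if it is $\mathcal P_{i+1}$-free and $F\setminus F_A$ does not cover it. Both $A$ and $B$ are open, and if $X$ is open then so is $X^*$. By Lemmas 3.1 and 3.3, the intersection and union of dependent open fragments are open.

**Fact 5.1.** *Every open fragment is dependent with $A$ or with $B$. Every open fragment inside $A$ or inside $B$ contains an end of an edge of $F_A$.*

*Proof.* An open fragment that crosses neither $A$ nor $B$ is $\mathcal P_i$-free. By the invariant, an edge of $F_A$ covers it. Both statements follow. ∎

The next lemma is where the order of the steps matters.

**Lemma 5.2.** *If an open fragment $X$ crosses $A$, then $X\cap A$ is an open child of $A$.*

*Proof.* We first show that neither $A_j$ nor $A_j^*$ splits $A$ when $j<i$. If $A$ meets $A_j$, then $A\subseteq A_j$ by laminarity.

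So let $A\cap A_j=\emptyset$, and suppose that $A_j^*$ splits $A$. Since $A$ does not cross $A_j^*$, (1) shows that $A_j$ does not split $B$. The large set $B$ cannot lie in $A_j$, so $A_j\subseteq S$. Now $Z=A\cap A_j^*$ is nonempty, and
$$|N(Z)|\le|A\setminus Z|+|S\setminus A_j|\le |A|-1+k-|A_j|<k.$$
As $B\subseteq Z^*$, this contradicts $k$-connectivity.

The fragment $M=X\cap A$ is open, so its cut crosses no $N(A_j)$ with $j>i$. For $j\le i$, neither $A_j$ nor $A_j^*$ splits $M$. By (1) and the maximality of $\mathcal K$, we get $N(M)\in\mathcal K$.

The connected set $B\subseteq M^*$ lies in a component $L$ of $N(M)$. Since $N(M)\ne S$, we have $L\supsetneq B$ and hence $|L|>h$. Thus $L^*$ is a demand with $M\subseteq L^*\subsetneq A$. So $M$ lies in a child $C$ of $A$.

The fragments $X$ and $C$ are dependent, because they share $M$ and $X^*$ meets $B\subseteq C^*$. The fragment $X$ is plain, and $N(C)$ is either a shredder or a member of $\mathcal P_{i+1}$. Therefore $X$ and $C$ are comparable. Since $X\not\subseteq A$, we get $C\subseteq X$, and so $M=C$. ∎

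**Definition 5.3 (Extension, window).** An *extension* of an open child $C$ is an open fragment $X$ with $X\cap A=C$ and $X^*\cap B\ne\emptyset$. Its *window* is the open fragment $X^*\cap B=(X\cup A)^*$.

An open child is an extension of itself. By Lemma 5.2, every open fragment that crosses $A$ is an extension of some child. For an extension $X$ of $C$, Lemma 3.1 gives $X^*\cup B=C^*$, and therefore
$$X^*\setminus B=C^*\setminus B.\tag{2}$$

**Lemma 5.4.** *If $X_1$ and $X_2$ are extensions of different children, then their windows are disjoint or have union $B$.*

*Proof.* Suppose that the windows meet, and put $D=X_1\cap X_2$. The fragments $X_1\cup A$ and $X_2\cup A$ are dependent. So $A\cup D$ is a fragment, and $(A\cup D)^*$ is the union of the windows. It suffices to show that $D=\emptyset$.

Suppose not. Then $X_1$ and $X_2$ are dependent, so $D$ is open. It is disjoint from $A$, so it is dependent with $B$ by Fact 5.1. That is, $D$ meets $B$, and $D^*=X_1^*\cup X_2^*$ meets $A$. Say $X_1^*$ meets $A$. Both $X_1$ and $X_1^*$ now meet both $A$ and $B$, so $X_1^*$ crosses $A$.

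We cannot have $D\subseteq B$. Otherwise the fragment $A\cup D\supsetneq A$ would have the plain cut $S$. Hence $A\not\subseteq D^*$, and $D^*$ also crosses $A$.

By Lemma 5.2, the sets $X_1^*\cap A\subseteq D^*\cap A$ are both children, so they are equal. Applying (2) to the extensions $X_1^*$ and $D^*$ gives $X_1\setminus B=D\setminus B$. But $X_1$ meets $A$ and $D$ does not, a contradiction. ∎

### 5.2 One Edge per Child Suffices

Call open children $C$ and $C'$ *opposite* if $C^*\cap A=C'$ and $C'^*\cap A=C$. Each child has at most one opposite. We select a fragment $X_C$ for every open child $C$ as follows.

1. If $C$ has no opposite, let $X_C$ be a maximal extension of $C$.
2. For an opposite pair $C,C'$, let $X_C$ be a maximal extension of $C$, and fix a vertex $v$ in its window. Let $X_{C'}$ be the largest open fragment $Y$ with $C'\subseteq Y$, $C\subseteq Y^*$ and $v\notin Y$.

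In the second rule, the eligible sets $Y$ include $C'$ and are closed under union. So $X_{C'}$ is well defined.

**Lemma 5.5.** *Every selected fragment is an extension of its child. Any edge set that joins each open child $C$ to the window of $X_C$ covers all open fragments that cross $A$.*

*Proof.* Suppose first that $C$ has no opposite. We show that $X_C$ contains every extension $X$ of $C$. An edge from $C$ to the window of $X_C$ then covers all of them.

The set $C^*\setminus B$ contains $S\setminus N(C)\neq\emptyset$. By (2), $X$ and $X_C$ are dependent, so $U=X\cup X_C$ is open and $U\cap A=C$. If $U^*$ meets $B$, then $U=X_C$ by maximality, as required.

Otherwise $U^*=C^*\setminus B$, and $U^*$ is dependent with $A$ by Fact 5.1. It meets $S$ and avoids $C$, so it crosses $A$. Thus $U^*$ is an extension of the open child $C'=C^*\cap A$. By (2), $C'^*\cap A=U\cap A=C$. So $C'$ is opposite to $C$, a contradiction.

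Now let $C,C'$ be opposite. Let $\Lambda$ be the family of open fragments $X$ with $C\subseteq X$ and $C'\subseteq X^*$. It is closed under union, and its members satisfy $X\cap A=C$ and $X^*\cap A=C'$. By (2), it contains every extension of $C$, and it contains $Y^*$ for every extension $Y$ of $C'$.

Put $W=X_{C'}^*\in\Lambda$. To show that $X_{C'}$ is an extension, we must show that $W$ meets $B$. Suppose it does not. We have $W\not\subseteq X_C$, since $v\in X_C^*\setminus W^*$. By the maximality of $X_C$, the set $(X_C\cup W)^*$ avoids $B$. By Fact 5.1, $X_C\cup W$ meets $B$, so $X_C$ meets $B$. Hence $X_C^*$ is an extension of $C'$. Now (2) gives $X_C\supseteq C'^*\setminus B\supseteq W$, a contradiction.

Finally, take any $X\in\Lambda$. If $v\in X^*$, then $X\cup X_C$ is an extension of $C$. So $X\subseteq X_C$, and the edge at $C$ covers $X$. If $v\notin X^*$, then $X^*\subseteq X_{C'}$, and the edge at $C'$ covers $X^*$ and hence $X$. ∎

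*Proof of Theorem 1.2.* We assign to the open children distinct edges of $F_A$, so that the edge assigned to $C$ has its end in $B$ inside the window of $X_C$.

To verify Hall's condition, take any $q$ open children. If their windows are pairwise disjoint, each window contains an end by Fact 5.1. Otherwise their union is $B$ by Lemma 5.4, so it contains an end of every edge of $F_A$. Moreover $|F_A|\ge q$, because each open child contains an end.

Pair the end assigned to $C$ with an end of $F_A$ inside $C$. Pair the remaining ends in $A$ and $B$ arbitrarily. This is a re-pairing at $S$.

Consider a $\mathcal P_{i+1}$-free fragment $X$ other than $A$ and $B$, which are clearly still covered.

- If $X$ is not open, then $F\setminus F_A$ covers it.
- If $X$ is open and its cut crosses $S$, then $X$ or $X^*$ crosses $A$, and Lemma 5.5 applies.
- Otherwise $X$ is $\mathcal P_i$-free, and it stays covered by Lemma 3.4(1).

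So the invariant holds for $i+1$. Re-pairing preserves all degrees, which proves the theorem. ∎

Together with Lemma 4.3, this gives $\mathrm{opt}(G)=\gamma$.

## 6 The Algorithm for Few Cores

**Lemma 6.1.** *Given the small cores, a minimum augmenting set can be found with high probability in $\tilde O(s\Phi+s^2n)$ time.*

### 6.1 Searching Among Free Fragments

One subroutine serves both to build the skeleton and to carry out the repair.

**Lemma 6.2.** *Suppose we are given a multiset $F_0$ of $O(n)$ edges, nonempty sets $I,J\subseteq V$, and a family $\mathcal P$ of pairwise non-crossing plain cuts with the laminar forest of their small sides. Let $\Lambda$ be the family of $\mathcal P$-free fragments $X$ of $G+F_0$ with $I\subseteq X$ and $J\subseteq X^*$. Let $\Pi$ be one of the conditions "$X$ is small", "$X^*$ meets a given set" and "$X$ avoids a given vertex". Assume that $I\in\Lambda$ and that $I$ satisfies $\Pi$.*

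*In $\tilde O(\Phi)$ time we can find a chain $I=X_0\subset\dots\subset X_p$ in $\Lambda$ such that no member of $\Lambda$ lies strictly between consecutive sets, and $X_p$ is maximal in $\Lambda$ subject to $\Pi$.*

*Proof.* Form the *split network* of $G+F_0$. Each vertex $v$ gives an arc $v^-v^+$ of capacity one and an infinite arc $v^+v^-$. Each edge $uv$ gives infinite arcs $u^+v^-$ and $v^+u^-$.

A set of finite outgoing capacity has the form $X^+\cup Y^-$ with $N[X]\subseteq Y$, and its capacity is $|Y\setminus X|$. So the minimum cuts from $I^+$ to $J^-$ are the sets $\hat X=X^+\cup N[X]^-$, where $X$ is a fragment of $G+F_0$ with $I\subseteq X$ and $J\subseteq X^*$. They are exactly the sets that contain $I^+$, avoid $J^-$, and have no outgoing arc in the residual graph of a maximum flow [PQ80].

We enforce freeness with extra arcs. Fix $x\in I$ and $y\in J$, and let $P$ be a side of a cut in $\mathcal P$. Let $P_1$ be whichever of $P$ and $V\setminus P$ avoids $x$. Let $P_2$ be whichever of $P^*$ and $V\setminus P^*$ avoids $y$. By (1), $X$ does not cross $P$ exactly when
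$$X\cap P_1\ne\emptyset\ \Longrightarrow\ P_2\subseteq N[X].$$
So it suffices to make all of $P_2^-$ reachable from all of $P_1^+$.

Number the vertices so that every small side is an interval. Then $P_1$ and $P_2$ are unions of $O(k)$ intervals. Add one segment tree directed away from the leaves $V^+$, and another directed toward the leaves $V^-$. Each $P$ now needs one auxiliary vertex and $O(k\log n)$ arcs. Since $|\mathcal P|\le2n$, the resulting digraph has $\tilde O(kn)$ arcs.

Start with the set reachable from $I^+$, and scan the remaining strongly connected components in reverse topological order. Add a component if it avoids $J^-$, all its successors are present, and $\Pi$ remains true. Each addition involves one strongly connected component, so no member of $\Lambda$ lies strictly between consecutive sets. The condition $\Pi$ is inherited by subfragments, so a rejected component never becomes acceptable later. The final set is therefore maximal. Each test of $\Pi$ takes time near-linear in the size of the component. ∎

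### 6.2 Building a Skeleton

**Algorithm 1.** Start with $\mathcal K=\emptyset$. For each small core $R$, do the following.

1. Let $\mathcal P$ be the set of plain cuts in $\mathcal K$, and set $X=R$.
2. Repeat $O(\log n)$ times: choose $y\in X^*$ uniformly at random, apply Lemma 6.2 with $F_0=\emptyset$, $I=X$, $J=\{y\}$ and the condition "small", and replace $X$ by the top of the returned chain.
3. Concatenate these chains, and add the cuts of all their members to $\mathcal K$.

A core crosses no fragment, since their intersection would be a smaller fragment. So $R$ is $\mathcal P$-free and the calls are valid.

**Lemma 6.3.** *With high probability, Algorithm 1 outputs a skeleton, and each demand appears in the chain of every small core it contains.*

*Proof.* We first show that the chain of $R$ is a maximal chain of small $\mathcal P$-free fragments. A free fragment between two consecutive members would belong to the family $\Lambda$ of that round, which Lemma 6.2 excludes.

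For the top of the chain, consider a vertex $z$ that lies in a small free fragment containing $R$. Let $X_z$ be the least such fragment. In a round where $X\cup X_z$ is small, we have $|(X\cup X_z)^*|\ge h>|X^*|/2$. So $y\in(X\cup X_z)^*$ with probability at least $1/2$. After such a round, maximality implies that $z\in X$ or that $X\cup X_z$ is large. Either outcome is permanent. A union bound over $z$ shows that no small free fragment properly contains the final $X$.

Distinct cuts in one chain are nested, so they do not cross (see Appendix A). They also cross no earlier cut. Hence $\mathcal K$ extends to a skeleton $\mathcal K'$.

Let $P$ be a demand of $\mathcal K'$, and let $R\subseteq P$ be a small core. Then $P$ was free when $R$ was processed, and it is dependent with every member $X$ of the chain of $R$. If their cuts differ, $P$ and $X$ are comparable. If they have the same cut $S$, then either $P$ is a component and $P\subseteq X$, or $P=L_S^*$ with $L_S$ large and $X\subseteq P$. By maximality, $P$ belongs to the chain. Every cut of $\mathcal K'$ has a demand, so $\mathcal K'=\mathcal K$. ∎

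### 6.3 Running Time

*Proof of Lemma 6.1.* We build a skeleton, apply Lemmas 4.4 and 4.3, and then run the steps of Section 5. The result covers every fragment and has $\gamma=\mathrm{opt}(G)$ edges.

*The skeleton.* Algorithm 1 makes $O(s\log n)$ calls to Lemma 6.2. Along a chain, $X$ grows and $X^*$ shrinks. Two union-find passes therefore give the number of components and the largest component on each side of every member. This identifies the plain cuts and the demands in $\tilde O(kn)$ time per chain. Each chain is stored by its successive differences, so rebuilding the laminar forest after a chain takes $\tilde O(sn)$ time.

*The matching.* Compatibility can be determined in $O(m)$ time per node, and the matching takes $O(s^3)$ time.

To bound the work at shredders, we claim that every ordinary demand $P$ of a shredder $S$ is a node. Let $A\supsetneq P$ be a demand. If $A$ avoids $S$, then $N(A)=S$. If $A$ meets $S$, then the two cuts are nested by Lemma 3.2(1), and $A$ contains all components of $S$ but one. In both cases $A$ contains a second component of $S$, and hence another small core. So there are $O(s)$ shredders, and each takes $O(m)$ time.

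*The repair.* The ends of $F$ never change. Call a child $C$ of $A$ *branching* if both $C$ and $A\setminus C$ contain an end. Distinct branching children contain distinct sets of ends, and these sets are laminar. So there are at most $4|F|\le4s$ branching children in total.

Suppose that $A$ has no branching child. Then any open child contains all the ends in $A$. By Fact 5.1 it is already joined to its window, so we skip this step.

Otherwise every open child of $A$ is branching. For each branching child, we test openness and find its opposite in $O(m)$ time. We then apply Lemma 6.2 with $F_0=F\setminus F_A$ and $\mathcal P=\mathcal P_{i+1}$.

- For a maximal extension of $C$, use $I=C$, $J=C^*\setminus B$ and the condition "$X^*$ meets $B$". By (2), all extensions are eligible. Conversely, an eligible $X$ has $(X\cap A)^*=X^*\cup B\supseteq C^*$, so $X\cap A=C$.
- For the second child $C'$ of an opposite pair, use $I=C'$, $J=C$ and the condition "$v\notin X$".

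This makes $O(s)$ calls. The Hall matchings take $O(s^3)$ time in total by augmenting paths. ∎

## 7 Listing Cores

**Lemma 7.1.** *With high probability, all small cores can be listed in $\tilde O(k\Phi)$ time. If $s\ge2k$, the large core, if there is one, can be found within the same time.*

*Proof.* It suffices to produce a list of small fragments that includes every small core. We then scan the list by increasing size and keep each set that is disjoint from those already kept. Fix a small core $R$.

A *global trial* from $x$ picks a random non-neighbor $y$ of $x$. With one flow, it finds the least fragment $X$ with $x\in X$ and $y\in X^*$, if one exists. The vertex $x$ has fewer than $2h$ non-neighbors and $|R^*|\ge h$. So if $x\in R$, the trial returns $R$ with probability at least $1/2$. If $n<2k$, we run $O(\log n)$ trials from every vertex. For $n\ge2k$, we use the faster of the following two methods.

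*Local flows.* This is the technique of [FNSYY20]. Try every power of two $\nu$, and consider the value for which the degree sum of $R$ lies in $(\nu/2,\nu]$. Sample $O((m/\nu)\log n)$ seeds $x$ with probability proportional to degree. If $\nu>(n-k)/14$, there are only $\tilde O(k)$ seeds, and we run a global trial from each.

Otherwise, repeat the following $k$ times for each seed. Search the residual split network from $x^+$ until $14k\nu$ arcs have been scanned. Choose one of them uniformly, and send one unit of flow from $x^+$ to its tail.

The search cannot stop early. If it did, the reached set would have capacity less than $k$. By $k$-connectivity it would contain $v^+$ for more than $n-k$ vertices $v$, and hence more than $k(n-k)\ge14k\nu$ arcs.

Let $x\in R$. While all units have ended outside $\hat R$, at most $7\nu$ residual arcs have their tail in $\hat R$. Indeed, at most $\nu+2|R|$ start in $R^+$, and flow conservation leaves at most two at each vertex of $N[R]^-$. So all $k$ units end outside $\hat R$ with probability at least $(1-\frac1{2k})^k\ge\frac12$.

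In that event no residual arc leaves $\hat R$. One more search of at most $7\nu$ arcs then finds a fragment inside $R$, which must be $R$. We discard outputs that are not small fragments. A seed costs $O(k^2\nu)$ time, for a total of $\tilde O(k^3n)$.

*Isolating cuts.* The isolating vertex cuts procedure of [LNPSY21] takes an independent set $I$ with $|I|\ge2$. For every $x\in I$, it finds a set $X\ni x$ that minimizes $|N(X)|$ subject to $I\setminus\{x\}\subseteq X^*$. It uses maximum flows of total size $\tilde O(m)$. Taking the minimum cut closest to $x$ in its last step gives the least such $X$.

Try every power of two $\ell$, and consider the value with $|N[R]|\in(\ell/2,\ell]$. Sample each vertex with probability $1/\ell$, and let $I$ be a maximal independent subset of the sample. With probability $\Omega(|R|/\ell)=\Omega(1/k)$, the sample has exactly one vertex in $N[R]$, and that vertex is in $R$. Independently, the sample meets $R^*$ with constant probability, since $|R^*|\ge n/4$. The procedure then returns $R$. So $\tilde O(k)$ repetitions suffice.

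*The large core.* Let $s\ge2k$, and let $T$ contain one vertex of each small core. For a random vertex $x\notin T$, a flow from $x^+$ to $T^+$ finds the least fragment that contains $x$ and avoids $T$, if there is one. Any such fragment contains the large core. By Lemma 3.5, it equals the large core when $x$ lies in that core. This has probability at least $h/n\ge1/4$. We keep the smallest result of $O(\log n)$ trials. ∎

## 8 Reducing the Number of Cores

Let $\tau=ck\log n$ for a sufficiently large constant $c$. Write $t$, $b$ and $\beta$ for the parameters of $G$. Call an edge set $M$ *safe* if $\mathrm{opt}(G+M)=\mathrm{opt}(G)-|M|$.

**Lemma 8.1.** *Suppose that $s\ge3\tau$. In $\tilde O(k\Phi)$ time we can find, with high probability, either a minimum augmenting set or a safe set $M$ with $t(G+M)=t-2|M|$. In the latter case, $|M|=\Omega(t)$ with probability at least $1/3$.*

### 8.1 The Lower Bound Is Exact

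We use the following result.

**Theorem 8.2 ([LN07]).** *If $b(G)\ge k+1$, then $\mathrm{opt}(G)=\beta(G)$.*

Jackson and Jordán [JJ05] proved the same equality when the optimum is $\Omega(k^3)$. We need a threshold that is nearly linear in $k$.

**Lemma 8.3.** *If $s\ge\tau$, then $\mathrm{opt}(G)=\beta(G)$.*

*Proof.* By Theorem 8.2, we may assume that $b\le k$. It suffices to partition the nodes of a skeleton into $\lceil t/2\rceil$ groups.

Let $w(U)$ be the number of small cores in a node $U$. Decompose the forest of nodes into $s$ chains by always continuing into a heaviest child. A top that lies properly inside another top has at most half its weight. Hence each vertex lies in at most $\lambda=1+\log_2s$ tops.

A top incompatible with a top $U$ must lie in $U$, contain $U$, meet $N(U)$, or have the same cut as $U$. The number of such tops is at most
$$w(U)+\lambda+k\lambda+k\le w(U)+s/100.\tag{3}$$

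At most one top $U_0$ has weight above $s/2$, and it is a maximal node. If there is a large core, we leave $U_0$ unpaired.

If there is no large core, choose a core $R$ inside $L_{N(U_0)}$ when $U_0$ is ordinary, and inside $U_0^*$ otherwise. The top $U'$ of the chain of $R$ is disjoint from $U_0$. Since $|U_0|>k$, the set $U_0$ meets $U'^*$. Fact 4.2 and the choice of $R$ show that $U_0$ and $U'$ are compatible, and we pair them.

At most $24$ tops have weight above $s/8$. By (3), those still unpaired, other than $U_0$, can be paired greedily with compatible tops. At least $s-50$ tops remain, and each is incompatible with fewer than $s/7$ others. By Dirac's theorem, their compatibility graph has a Hamiltonian cycle. So all but at most one of them can be paired.

This gives $\lceil s/2\rceil$ groups, or $\lceil(s+1)/2\rceil$ if $U_0$ was left unpaired. In the latter case $t=s+1$. ∎

For the rest of the section, assume that $s\ge3\tau$. List the cores and choose one *terminal* in each. Every fragment contains a terminal. Call a matching $M$ on the terminals *clean* if $|M|\le t/4$ and every fragment of $G+M$ contains an unmatched terminal.

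**Lemma 8.4.** *If $M$ is clean, then $t(G+M)=t-2|M|$. If also $b(G+M)-1\le\beta-|M|$, then $M$ is safe.*

*Proof.* The cores of the unmatched terminals remain cores, and at least $\tau$ of them are small. By Lemma 3.5, the cores of $G+M$ are disjoint. Each contains an unmatched terminal, so there are no others. Now apply Lemma 8.3 to $G$ and to $G+M$. ∎

### 8.2 A Cut with Many Components

Put $\varepsilon=1/20000$. We first list all cuts with at least $\varepsilon t$ components, using an observation of [CT99].

Such a cut $S$ separates two random terminals with constant probability. Compute $k$ openly disjoint paths between these terminals. At least $\varepsilon t-2$ components of $S$ avoid the paths, and each is a component of the graph with the paths deleted. So group the components of that graph by their neighborhoods. Every fragment contains a terminal, so only $O(1)$ neighborhoods of size $k$ occur $\varepsilon t-2$ times or more. We check each of them in $O(m)$ time. With $O(\log n)$ repetitions, we find all the desired cuts.

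**Lemma 8.5.** *If $b\ge\varepsilon t$, then in $O(m)$ further time we can find a minimum augmenting set, or a clean and safe matching of size $\mu=\lfloor\varepsilon t/2\rfloor$.*

*Proof.* Let $S$ be a cut with $b>k$ components. Every other cut misses one of them, so it is nested with $S$. Consequently, every fragment with a cut other than $S$ either lies in one component of $S$ or contains all components but one. In particular, every core lies in a component. Let $P$ be a component with the most terminals, say $t_P$.

*Case 1: $t_P\le\beta$.* Place an edge end at each terminal. Add further ends until there are $2\beta$ in total, with at most $\beta$ in each component. List the ends component by component, and join the $j$-th to the $(j+\beta)$-th. These are $S$-edges, and Lemma 3.4(2) re-pairs them to connect all components of $S$.

For a fragment $X$ with a different cut, $X$ or $X^*$ lies in one component, and the edge at one of its terminals covers it. So these $\beta$ edges form a minimum augmenting set.

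*Case 2: $t_P>\beta$.* Then $b-1\le t-t_P<t/2$. Call a cut $S'\ne S$ *dangerous* if it has more than $t/2-\mu+1$ components.

At most one cut is dangerous. Otherwise two of them, together with $S$, would be pairwise nested. Discarding two components of each would leave more than $3(t/2-\mu-1)>t$ disjoint fragments.

If a dangerous cut $S'$ exists, then $b>t/2-\mu+1$. Every component of $S$ other than $P$ then has at most $t-t_P-(b-2)<\mu+1$ terminals. Hence all components of $S'$ but one, say $D'$, lie in $P$, and $D'$ contains the other components of $S$.

Let $M$ join terminals in $\mu$ distinct components other than $P$ to $\mu$ distinct terminals of $P$. If $S'$ exists, take the latter terminals from distinct components of $S'$ other than $D'$.

The component $P$ and at least two other components keep unmatched terminals. So a fragment whose terminals are all matched lies in one component, or is a union of components other than $P$. In either case $M$ covers it, so $M$ is clean.

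Both $S$ and $S'$ lose $\mu$ components, and all other cuts have at most $t/2-\mu+1$. By Lemma 8.4, $M$ is safe. ∎

### 8.3 No Cut with Many Components

Now assume that $b<\varepsilon t$. Let $\Gamma$ be the graph on the terminals in which $xy$ is an edge if some fragment has exactly the terminals $x$ and $y$. This graph appears only in the analysis. The next lemma plays the role of Jordán's lemma on saturating edges [Jor95].

**Lemma 8.6.** *The average degree of $\Gamma$ is at most $1+t/100$.*

*Proof.* Suppose that two terminals $x,y$ have $q=b+k+1$ common neighbors $z_1,\dots,z_q$. Let $X_i$ and $Y_i$ be fragments with terminal sets $\{x,z_i\}$ and $\{y,z_i\}$. Together these sets omit more than $k$ terminals, so Lemma 3.1 applies to all the intersecting pairs below.

For $i\ne j$, the set $X_i\cap Y_j$ has no terminal, so it is empty. Hence the sets $Z_i=X_i\cap Y_i$ are disjoint. For every nonempty index set $I$, the set
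$$\bigcup_{i\in I}Z_i=\Big(\bigcup_{i\in I}X_i\Big)\cap\Big(\bigcup_{i\in I}Y_i\Big)$$
is a fragment.

If the union of two disjoint fragments is a fragment, then their closed neighborhoods share exactly $k$ vertices, by inclusion-exclusion. Put $S=N[Z_1]\cap N[Z_2]$. For $i\ge3$, the set $N[Z_i]$ meets each of $N[Z_1]$, $N[Z_2]$ and $N[Z_1]\cup N[Z_2]$ in exactly $k$ vertices. These three intersections must coincide, so $S\subseteq N[Z_i]$. At least $q-k>b$ of the sets $Z_i$ avoid $S$, and they all have $N(Z_i)=S$. This contradicts the definition of $b$.

So any two terminals have at most $b+k\le2\varepsilon t$ common neighbors. Counting paths of length two and using convexity, the average degree $d$ satisfies $d(d-1)\le2\varepsilon t^2=(t/100)^2$. ∎

**Algorithm 2.**

1. Choose a uniformly random matching $M_0$ of $\mu=\lfloor t/4\rfloor$ pairs of terminals.
2. List the cores of $G+M_0$. Call a core *bad* if all its terminals are matched.
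3. For each bad core, select an edge of $M_0$ with an end in it. Delete the selected edges, and return the remaining matching $M$.

The graph $G+M_0$ retains at least $\tau$ small cores. So its cores are disjoint, and Lemma 7.1 lists them all.

**Lemma 8.7.** *The matching $M$ is clean and safe. With probability at least $1/2$, it has at least $\mu/5$ edges.*

*Proof.* Let $X$ be a fragment of $G+M$. If $M_0$ covers $X$, then $X$ contains an end of a deleted edge. Otherwise $X$ contains a core of $G+M_0$. That core contains either a terminal unmatched by $M_0$ or an end of a deleted edge. So $M$ is clean. It is safe by Lemma 8.4, since $b(G+M)\le b<t/4\le\beta-|M|$.

For a terminal $x$, let $W_x$ be the union of all fragments that contain $x$ and at most one other terminal. Let $Q_x$ be the set of terminals in $N[W_x]$. If $\deg_\Gamma(x)\le t/2$, then $W_x$ is a fragment by Lemma 3.1, and $|Q_x|\le\deg_\Gamma(x)+1+k$. Otherwise $|Q_x|\le t\le2\deg_\Gamma(x)$. By Lemma 8.6, the average of $|Q_x|$ is at most $t/50+k+3\le(t-1)/40$.

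Call $x$ *unlucky* if $M_0$ matches it into $Q_x$. The expected number of unlucky terminals is at most $2\mu/40$. With probability at least $1/2$, there are at most $\mu/10$.

Every terminal of a bad core has its partner in the closed neighborhood of that core. So a bad core with at most two terminals contains an unlucky one. At most $2\mu/3$ bad cores have three or more terminals. Hence at most $\mu/10+2\mu/3<4\mu/5$ edges are deleted. ∎

*Proof of Lemma 8.1.* List the cores and all cuts with at least $\varepsilon t$ components. If there is such a cut, apply Lemma 8.5. Otherwise run Algorithm 2 and apply Lemma 8.7. Lemma 8.4 gives the new value of $t$. The calls to Lemma 7.1 dominate the running time. ∎

## 9 Finding a Minimum Augmenting Set

*Proof of Theorem 1.1.* Compute the forest decomposition of Nagamochi and Ibaraki [NI92] in $O(m)$ time. Find $k$ by running [FNSYY20] or [LNPSY21] on the union of the first $2,4,8,\dots$ forests, until the connectivity found is less than the number of forests.

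The union of the first $k+1$ forests has $O(kn)$ edges. After the deletion of any set of at most $k$ vertices, it has the same components as $G$ [NI92, CT99]. It therefore has the same fragments and the same minimum augmenting sets, and we replace $G$ by it.

List the small cores by Lemma 7.1. While $s\ge3\tau$, apply Lemma 8.1. Stop if it completes the augmentation. Otherwise add the safe edges to the graph and to the solution, and list the cores again. Each round reduces $t$ by a constant factor with constant probability, so there are $O(\log n)$ rounds with high probability. At most $n$ edges are added in total, so the graph keeps $O(kn)$ edges.

Once $s<3\tau$, Lemma 6.1 finishes in $\tilde O(k\Phi+k^2n)$ time. All earlier edges were safe, so the combined solution is minimum. The total time is
$$O(m)+\tilde O(k\Phi)=O(m)+\min\{\tilde O(k^3n),\,k^2n^{1+o(1)}\}.\qquad∎$$

## 10 Conclusion and Open Problems

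Vertex connectivity can be increased by one, optimally, in about the time of $k$ flow computations. Three questions remain.

First, is $m^{1+o(1)}$ time possible for every $k$? Our repair procedure runs a global flow at each branching point of the skeleton, and we do not know how to share this work. Second, can the algorithm be made deterministic at a similar cost? Third, our result does not settle the complexity of raising the connectivity by an arbitrary amount. Section 5 relies on all relevant separators having the same size, and this fails in the general problem.

## Appendix A. Omitted Proofs from Section 3

*Proof of Lemma 3.1.* By submodularity, $|N(X\cap Y)|+|N(X\cup Y)|\le2k$. The first term is at least $k$. The second is at least $k$ if $X^*\cap Y^*\ne\emptyset$, and otherwise it equals $|V\setminus(X\cup Y)|$. This proves the claims about fragments and dependence. The identity $(X\cup Y)^*=X^*\cap Y^*$ holds by definition. Applying it to $X^*$ and $Y^*$ gives the other identity. ∎

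*Proof of Lemma 3.2.* For part 1, let $P$ be a component of $S$ that avoids $S'$. The connected set $P\cup(S\setminus S')$ lies in a component $D'$ of $S'$. Any other component $P'$ of $S'$ avoids $S$, so it lies in a component $D$ of $S$, and $S'=N(P')\subseteq D\cup S$. Since $D$ contains $S'\setminus S\ne\emptyset$, it does not depend on $P'$. The components of $S$ other than $D$ avoid $S'$ and are adjacent to $S\setminus S'$. So they lie in $D'$.

For parts 2 and 3, let $X$ and $Y$ be dependent fragments with cuts $S$ and $S'$. If they are comparable, the cut of the larger avoids the smaller, and part 1 applies. This proves part 2.

Nested cuts do not cross. Indeed, if $D\not\subseteq X$, then $X\subseteq D'\subseteq Y$. If $D\subseteq X$, then $X^*\subseteq D'\subseteq Y^*$.

Finally, suppose that $S$ is a shredder. Choose a component $P\subseteq X$ that meets $Y$, a component inside $X^*$ that meets $Y^*$, and a third component $Q$. Both $Z=P$ and $Z=P\cup Q$ are dependent with $Y$. For each of them, Lemma 3.1 gives
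$$k=|N(Z\cap Y)|=|S\cap N[Y]|+|Z\cap S'|.$$
Hence $Q\cap S'=\emptyset$. The cuts are nested by part 1, so they do not cross. ∎

*Proof of Lemma 3.3.* Suppose that $X\cap Y$ crosses a side $P$ of a cut in $\mathcal P$. Then $P^*$ meets $X^*\cup Y^*$, say in $X^*$. So $X$ and $P$ are dependent and hence comparable. As $X\not\subseteq P$, we get $P\subseteq X$. Now $P^*\supseteq X^*$ meets $Y^*$, and the same argument gives $P\subseteq Y$. Thus $P\subseteq X\cap Y$, a contradiction. For the union, apply this to $X^*$ and $Y^*$. ∎

*Proof of Lemma 3.4.* Part 1 is trivial if no $S$-edge is an $S'$-edge. Otherwise the cuts have dependent fragments, so they are nested, with components $D$ and $D'$ as in the definition. An $S$-edge with an end in a component $P'\ne D'$ of $S'$ has that end in $D$. Its other end is therefore in $D'$. An $S$-edge with no such end is not an $S'$-edge. So the contribution of the $S$-edges to $F/S'$ depends only on their multiset of ends.

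For part 2, suppose that $F/S$ is disconnected. By the edge count, some edge $uv$ lies on a cycle. Take an edge $xy$ in another connected part, and replace the two edges by $ux$ and $vy$. This merges the two parts. To obtain linear time, maintain a spanning forest and merge the parts that contain cycles first, using non-forest edges whenever they are available. ∎

*Proof of Lemma 3.5.* Let $L$ be a large core. Every small core has a vertex outside $L$. Suppose that a small core $R$ meets $L$. Then $R\cap L$ is not a fragment, so $R\cup L$ omits fewer than $k$ vertices by Lemma 3.1. But each of the other $s-1\ge k$ small cores has a vertex outside $R\cup L$, a contradiction.

Thus the union of two large cores omits more than $k$ vertices. Each has at least $h$ vertices, so they intersect. Their intersection is a fragment by Lemma 3.1, so they are equal. ∎
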